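\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bP}{\bar\Phi}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Dimensionality of Anisotropic Random Geometric Graphs, from Dense to Sparse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when an anisotropic Gaussian random geometric graph can be told apart from the Erd\H os--R\'enyi graph $G(n,p)$, for every covariance and every density from $p\asymp1/n$ upwards. Let $\alpha$ be the vector of eigenvalues of the covariance, and let $p\le1/2$. The total variation distance tends to $0$ if and only if
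\[
\Big(np\log\tfrac1p\Big)^{3/2}\Big(\tfrac{\norm\alpha_3}{\norm\alpha_2}\Big)^3+n^{3/2}p\,\log^2\!\tfrac1p\,\Big(\tfrac{\norm\alpha_4}{\norm\alpha_2}\Big)^4
\]
tends to $0$, and it tends to $1$ when this quantity diverges. The case of fixed $p$ is due to Eldan and Mikulincer and to Brennan, Bresler and Huang. The same argument shows that the spherical model is indistinguishable from $G(n,p)$ whenever $d\gg(np\log\frac1p)^3$ and $p\gtrsim1/n$. This includes the threshold $d\gg\log^3n$ conjectured by Bubeck, Ding, Eldan and R\'acz for constant average degree. The proof randomizes the signs of the coordinates one at a time and bounds the cost of each step by a sum over cycles.
\end{abstract}
\centerline{\emph{Keywords:} random geometric graphs, sparse graphs, total variation, effective dimension}

\section{Introduction}
Eldan and Mikulincer \cite{EM} asked how much of a non-isotropic latent geometry is visible in a random graph, and studied the question for a fixed edge density. Here we answer it for all densities at which the average degree is at least a constant.

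The motivation comes from networks whose vertices carry many attributes of unequal importance. In such networks a vertex is usually joined to only a tiny fraction of the others, so it is natural to let the density vanish. We will see that this changes the notion of dimension that governs the problem.

Let $\alpha\in[0,\infty)^d$ be non-zero, and let $X_1,\dots,X_n$ be independent with law $\mathcal N(0,\mathrm{diag}(\alpha))$. The graph $G(n,p,\alpha)$ joins $i$ to $j$ when $\langle X_i,X_j\rangle\ge t$, where $t$ is chosen to make the probability of an edge equal to $p$. Given one graph $G$, the task is to decide between
\[
H_0:G\sim G(n,p)\qquad\text{and}\qquad H_1:G\sim G(n,p,\alpha).
\]
If the points are instead uniform on a sphere in $\RR^d$, the graph is denoted by $G(n,p,d)$. All of $p,d,\alpha$ may depend on $n$. We write
\[
d_3=\Big(\frac{\norm\alpha_2}{\norm\alpha_3}\Big)^6,\qquad d_4=\Big(\frac{\norm\alpha_2}{\norm\alpha_4}\Big)^4
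\]
for the two effective dimensions introduced in \cite{EM}.

\subsection{Previous work}
For fixed $p$, Bubeck, Ding, Eldan and R\'acz \cite{BDER} located the threshold for $G(n,p,d)$ at $d\asymp n^3$. In the anisotropic model, \cite{EM} proved that detection is possible when $d_3\ll n^3$ and impossible when $d_4\gg n^3$. Brennan, Bresler and Huang \cite{BBH} closed the gap, confirming a conjecture of \cite{EM}.

\begin{theorem}[\cite{EM,BBH}]\label{thm:old}
Fix $p\in(0,1)$. The distance $\TV(G(n,p),G(n,p,\alpha))$ tends to $1$ if $d_3/n^3\to0$, and to $0$ if $d_3/n^3\to\infty$.
\end{theorem}

Both impossibility proofs compare the whole matrix of inner products with a Gaussian matrix. That comparison does not involve $p$, so it cannot give the threshold for sparse graphs.

Most work on $p\to0$ concerns the sphere. For $p=c/n$ it was conjectured in \cite{BDER} that the threshold is $d\asymp\log^3n$. Liu, Mohanty, Schramm and Yang \cite{LMSY} showed that signed triangles detect the geometry when $d\ll(np\log\frac1p)^3$, and conjectured that this is sharp. Improving on \cite{BBN}, they proved impossibility for $d\gg n^3p^2\,\mathrm{polylog}(n)$, and for $d\gg\log^{36}n$ when $p=c/n$. The conjecture was recently proved for $p\ge n^{-1/5}\mathrm{polylog}(n)$ by Hunter, Milojevi\'c and Sudakov \cite{HMS}. Du, Mao, Sun, Wu and Xu proved it for $p\gtrsim n^{-2/3}/\log n$ in \cite{DMS1}, and then for $p\ge n^{-1+\delta}$, even in relative entropy, in \cite{DMS2}. Average degrees of size $n^{o(1)}$ are not covered by these results.

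Gaussian points behave differently from spherical ones. In the isotropic case, Bangachev and Bresler \cite{BB} showed that signed wedges (paths with two edges) outperform signed triangles when $p$ is small, and found the threshold for low-degree tests up to logarithmic factors. We know of no earlier sharp information-theoretic threshold for the sparse anisotropic model.

\subsection{Main results and ideas}
Throughout, we assume that for some constant $c_0>0$,
\begin{equation}\label{eq:range}
p_*:=\min(p,1-p)\ge c_0/n.
\end{equation}
Put $L=\log(1/p_*)$ and
\[
\theta_3=\frac{(np_*L)^{3/2}}{\sqrt{d_3}},\qquad \theta_4=\frac{n^{3/2}p_*L^2}{d_4},\qquad\theta=\theta_3+\theta_4 .
\]

\begin{theorem}\label{thm:main}
Assume \eqref{eq:range}, and let $\alpha$ be arbitrary.

(a) If $\theta\to\infty$, then $\TV(G(n,p),G(n,p,\alpha))\to1$.

(b) $\TV(G(n,p),G(n,p,\alpha))\to0$ if and only if $\theta\to0$. Moreover, the distance is always at most $C\theta+o(1)$, where $C$ depends only on $c_0$.
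\end{theorem}

So both dimensions of \cite{EM} are needed. Since $d_4\le d_3\le d_4^{3/2}$, we have
\[
\theta_4\le\frac{\theta_3^{4/3}}{\sqrt n\,p_*},\qquad \theta_3^2\le n^{3/2}p_*^2L\,\theta_4 .
\]
Hence $d_3$ alone decides the problem when $p_*\ge n^{-1/2}$, which contains Theorem \ref{thm:old}. When $p_*^2L\le n^{-3/2}$, it is decided by $d_4$ alone. For isotropic Gaussian points the threshold is $d\asymp\max\{(np_*L)^3,\,n^{3/2}p_*L^2\}$.

The term $\theta_4$ comes from fluctuations of the expected degrees. There are none on the sphere, and there our proof gives the conjectures of \cite{BDER,LMSY} in the whole range \eqref{eq:range}.

\begin{theorem}\label{thm:sphere}
Assume \eqref{eq:range}. If $d/(np_*L)^3\to\infty$, then $\TV(G(n,p),G(n,p,d))\to0$.
\end{theorem}

We do not treat $np_*\to0$. Nor do we compute the limiting distance when $\theta\asymp1$; for the sphere and fixed $p$ this was done by Mao and Wee \cite{MW}.

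The positive half of Theorem \ref{thm:main} is the following statement. Its proof uses signed triangles and signed wedges, together with two cruder tests for very small $d_4$.

\begin{theorem}\label{thm:tests}
Assume \eqref{eq:range}. The distance $\TV(G(n,p),G(n,p,\alpha))$ tends to $1$ if $\theta\to\infty$, and it stays away from $0$ if $\theta$ does.
\end{theorem}

The main new idea is in the negative half. Write $\langle X_i,X_j\rangle=\sum_k\alpha_kx_{ik}x_{jk}$, where the $x_i$ are standard Gaussian vectors. On the sphere, take $x_i$ of length $\sqrt d$ and $\alpha=(d^{-1/2},\dots,d^{-1/2})$, so that $d_3=d$. Let $G^{\pm}$ be the graph obtained by thresholding
\[
\sum_k\eps_{ijk}\,\alpha_kx_{ik}x_{jk}
\]
at the same level $t$, where the $\eps_{ijk}$, $i<j$, are independent uniform signs.

\begin{theorem}\label{thm:signs}
Assume \eqref{eq:range}. Let $G=G(n,p,\alpha)$ with $\theta$ smaller than a suitable constant, or let $G=G(n,p,d)$ with $\theta_3\to0$. Then $\TV(G,G^\pm)\le C\theta_3+o(1)$.
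\end{theorem}

We introduce the signs one coordinate at a time, beginning with the smallest $\alpha_k$. In one step we reveal everything except the signs of the $k$th coordinates of the points. The hidden variables are then $n$ bits, and the $\chi^2$ divergence is a sum over even subgraphs, as in the high-temperature expansion of the Ising model. Its logarithm is at most a sum over cycles. The signs introduced earlier act as noise, and this keeps the weight of a cycle small. At the end, the edge probabilities of $G^\pm$ are so close to $p$ that a direct comparison with $G(n,p)$ is possible.

Treating the coordinates one at a time is an idea of \cite{BBH}, where it is applied to the large coordinates of the Wishart matrix. Our Lemma \ref{lem:influence} is a variant of the influence bounds for biased halfspaces of Keller and Klein \cite{KK}, proved in the manner of the concentration inequalities of Chen and Shao \cite{CS}.

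\section{Preliminaries}
The letters $c,C$ denote positive constants that depend only on $c_0$, unless stated otherwise. The symbols $\lesssim,\gtrsim,\asymp$ hide such constants, and $n$ is assumed to be large. We put $\ell=\log n$.

Discard the zero entries of $\alpha$ and normalize so that
\[
\norm\alpha_2=1,\qquad0<\alpha_1\le\dots\le\alpha_d=:a.
\]
Then $\norm\alpha_4^4\le a\norm\alpha_3^3$, $\ \norm\alpha_3^3\le\norm\alpha_4^2$ and $a^2\le\norm\alpha_4^2\le a$. By passing to the complementary graph we may assume that $p\le\frac12$, provided that we allow a global sign $\iota\in\{\pm1\}$. Thus our graph has the kernel
\[
K(x,y)=\one\{W(x,y)\ge t\},\qquad W(x,y)=\iota\sum_k\alpha_kx_ky_k,\qquad t\ge0 .
\]
By \eqref{eq:range}, $\log2\le L\lesssim\ell$ and $npL\gtrsim\ell$. We also set
\[
\gamma=L^2\norm\alpha_4^4,\qquad\text{so that}\qquad\theta_4=n^{3/2}p\gamma .
\]

The points $x,x',y,x_i$ are independent, and are either standard Gaussian or uniform on the sphere of radius $\sqrt d$. For a random variable, $\norm\cdot_r$ is the $L^r$ norm. For a symmetric $F$ with values in $[0,1]$, let $G(F)$ be the graph whose edges, given the points, are independent with probabilities $F(x_i,x_j)$. The obvious coupling gives
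\begin{equation}\label{eq:couple}
\TV(G(F),G(F'))\le n^2\,\EE|F-F'|.
\end{equation}
We regard a bounded symmetric $F$ as an integral operator, and write $F^{(2)}(x,x')=\EE_yF(x,y)F(x',y)$. For $m\ge3$, the number $\tr F^m$ is the expected product of $F$ along a cycle of length $m$.

Let $\phi$ be the standard normal density and $\bP$ its upper tail. For $z\ge0$,
\begin{equation}\label{eq:mills}
\phi(z)\asymp(1+z)\bP(z),\qquad\text{and}\quad e^{z^2/2}\bP(z)\text{ is decreasing}.
\end{equation}

We use three inequalities from the literature. First, let $j\in\{1,2,3\}$, and let $\xi_k$ be independent and centered with $\PP(|\xi_k|>u)\le C\exp(-cu^{1/j})$. By \cite[Theorem 3.1]{KC}, for $b\in\RR^d$ and $\lambda>0$,
\begin{equation}\label{eq:tail}
\PP\Big(\Big|\sum b_k\xi_k\Big|>C\big(\sqrt\lambda\norm b_2+\lambda^j\norm b_\infty\big)\Big)\le Ce^{-\lambda}.
\end{equation}
For $j=1$ this is Bernstein's inequality. Second, the main theorem of \cite{JSW}, applied to independent uniform signs $\eps_k$ and a unit vector $b$, states that
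\begin{equation}\label{eq:cramer}
\PP\Big(\sum b_k\eps_k\ge z\Big)=\bP(z)\Big(1+O\big((1+z)^3\norm b_3^3\big)\Big),\qquad0\le z\le\norm b_3^{-1},
\end{equation}
with an absolute implied constant. Third, by \cite{Rio}, martingale differences $M_i$ satisfy
\begin{equation}\label{eq:rio}
\Big\lVert\sum M_i\Big\rVert_r^2\le(r-1)\sum\norm{M_i}_r^2,\qquad r\ge2 .
\end{equation}

The sphere is handled through the following standard fact (see \cite{DF}), which we call \emph{domination}. For large $d$ and $m\le2d/3$, an $m$-dimensional projection of a spherical point has density at most $C$ times the standard Gaussian density. Indeed, the ratio of the densities at $z$ is
\[
\frac{\Gamma(d/2)}{\Gamma((d-m)/2)\,(d/2)^{m/2}}\Big(1-\frac{|z|^2}d\Big)_+^{(d-m-2)/2}e^{|z|^2/2}.
\]
It is largest at $|z|^2=m+2$, where it is bounded by Stirling's formula. By splitting the coordinates into two halves, we see that \eqref{eq:tail} and Hoeffding's inequality remain valid on the sphere, with different constants, for sums $\sum_kf_k(x_k,y_k)$ centered at their Gaussian means.

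Finally, $\Ent$ denotes relative entropy. We use $2\,\TV^2\le\Ent\le\log(1+\chi^2)$ and the joint convexity of $\Ent$.

\section{Estimates for degrees and triangles}\label{sec:est}
In this section and the next the points are Gaussian. Define
\[
s(x)^2=\sum\alpha_k^2x_k^2,\qquad\rho(x,x')=\sum\alpha_k^2x_kx_k',\qquad D(x)=\EE_yK(x,y)=\bP\big(t/s(x)\big),
\]
and let $B=K-p$ and $g=D-p$. Primes indicate evaluation at $x'$. Given $x$ and $x'$, the pair $(W(x,y),W(x',y))$ is Gaussian, with variances $s^2,s'^2$ and covariance $\rho$.

\begin{lemma}\label{lem:degree}
If $p\to0$, then $\EE\min\{(D/p-1)^2,1\}\gtrsim\min(\gamma,1)$ and $\EE D^2=o(p)$.
\end{lemma}
\begin{proof}
We have $\EE s^2=1$ and $\EE s^4\le3$. The Paley--Zygmund inequality gives $\PP(s^2\ge\frac12)\ge\frac1{12}$. Hence $p\ge\bP(\sqrt2t)/12$, and so $t^2\gtrsim L$.

The variable $s^2-s'^2$ has second moment $4\norm\alpha_4^4$ and fourth moment $O(\norm\alpha_4^8)$. By the Paley--Zygmund and Markov inequalities, with probability at least $c$ we have both $|s^2-s'^2|\ge\norm\alpha_4^2$ and $s,s'\le C$. On this event \eqref{eq:mills} yields
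\[
|\log D-\log D'|\ge\tfrac12t^2|s^{-2}-s'^{-2}|\gtrsim\sqrt\gamma .
\]
Thus $|\log(D/p)|\gtrsim\sqrt\gamma$ with probability at least $c/2$, which proves the first claim.

For the second, fix $M$. The function $s$ is $a$-Lipschitz and has mean at most $1$. Once $t\ge2M$, Gaussian concentration gives
\[
\EE D^2\le\bP(M)\,p+\PP(s>t/M)\le\bP(M)\,p+e^{-t^2/(8M^2a^2)}.
\]
By symmetry, $p\ge\frac12\PP(ax_dy_d\ge t)\ge\bP(\sqrt{t/a})^2\gtrsim e^{-2t/a}$. Since $t/a\to\infty$, the last term in the display is $o(p)$. Now let $M\to\infty$.
\end{proof}

\begin{lemma}\label{lem:twopoint}
Suppose that $\gamma\to0$. Then $1+t^2\asymp L$ and $\phi(t)\asymp p\sqrt L$. There is a symmetric function $\omega(x,x')\ge0$ with $\norm\omega_r\lesssim r\sqrt\gamma$ for $1\le r\le c/\sqrt\gamma$, such that
\begin{gather*}
|g(x)|\lesssim p\,\omega,\qquad K^{(2)}\lesssim p^2(1+\omega),\\
|B^{(2)}-\phi(t)^2\rho|\lesssim p^2\omega^2,\qquad|B^{(2)}|\lesssim p^2\omega(1+\omega).
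\end{gather*}
\end{lemma}
\begin{proof}
By \eqref{eq:tail}, $t\lesssim\sqrt L+La\lesssim\sqrt L$. Put
\[
u=|s^2-1|+|s'^2-1|+|\rho|,\qquad\zeta=\sqrt\gamma+Lu,\qquad\omega=\zeta e^{C\zeta},
\]
with $C$ large. By \eqref{eq:tail}, $\norm\zeta_r\lesssim r\sqrt\gamma$ for all $r\ge1$. The bound on $\norm\omega_r$ follows from the Cauchy--Schwarz inequality.

Let $f$ be the conditional density of $(W(x,y),W(x',y))$. If $u\le c$, then
\begin{equation}\label{eq:density}
\big|\log f(z)-\log\big(\phi(z_1)\phi(z_2)\big)\big|\lesssim u(1+|z|^2).
\end{equation}
By \eqref{eq:mills}, if a standard normal variable is conditioned to exceed $t$, its square is stochastically dominated by $t^2$ plus an exponential variable of mean $2$. Integrating \eqref{eq:density} over $[t,\infty)^2$, and arguing likewise in one dimension, we get
\[
\big|K^{(2)}/\bP(t)^2-1\big|\le e^{CLu}-1,\qquad\big|D/\bP(t)-1\big|\le e^{CLu}-1 .
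\]
For $u>c$ these bounds hold trivially, because $\bP(t)\ge e^{-CL}$. Averaging the second one gives $p=\bP(t)(1+O(\sqrt\gamma))$. This proves the claims about $t$, $\phi(t)$, $g$ and $K^{(2)}$.

Next, $B^{(2)}=K^{(2)}-DD'+gg'$. If $Lu>c$, then each of these three terms is $O(p^2\omega^2)$, and so is $\phi(t)^2\rho$. Suppose that $Lu\le c$. The derivative of a bivariate normal orthant probability with respect to the covariance is the density at the corner. Integrating in the covariance from $0$ to $\rho$ and using \eqref{eq:density}, we obtain
\[
K^{(2)}-DD'=\phi(t)^2\rho\,(1+O(Lu))=\phi(t)^2\rho+O(p^2\omega^2).
\]
The last bound of the lemma follows since $\phi(t)^2|\rho|\lesssim p^2\omega$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Suppose that $aL^3\to0$. Then $\iota\tr B^3\gtrsim p^3L^{3/2}\norm\alpha_3^3$, and
\begin{equation}\label{eq:holder}
\EE\big[|B|(1+\omega)^3\big]\lesssim p,\qquad\EE\big[|B|\,\omega^2(1+\omega)^3\big]\lesssim pL^2\gamma .
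\end{equation}
\end{lemma}
\begin{proof}
We have $L\sqrt\gamma\le L^2a\to0$, so Lemma \ref{lem:twopoint} applies. With $r=L+2$, it gives $\norm\omega_{5r}\lesssim L\sqrt\gamma$, while $\norm B_{r/(r-1)}\lesssim p$. H\"older's inequality gives \eqref{eq:holder}. Since $\EE\rho=0$,
\[
\tr B^3=\EE[BB^{(2)}]=\phi(t)^2\,\EE[K\rho]+O(p^3L^2\gamma).
\]
The error is at most $Cp^3L^4a\norm\alpha_3^3=o(p^3L^{3/2}\norm\alpha_3^3)$. Given $y$, the variables $W(x,y)$ and $\rho(x,y)$ are jointly Gaussian, so
\[
\iota\,\EE[K\rho]=\EE\Big[\frac{\phi(t/s(y))}{s(y)}\sum_k\alpha_k^3y_k^2\Big].
\]
The fraction is at least $c\phi(t)$ on the event $|s(y)^2-1|\le1/(2L)$. The complement of this event has probability $O(\gamma)$, so by Cauchy--Schwarz it carries an $O(\sqrt\gamma)$ fraction of $\EE\sum\alpha_k^3y_k^2$. Hence $\iota\,\EE[K\rho]\gtrsim\phi(t)\norm\alpha_3^3$.
\end{proof}

\section{Proof of Theorem \ref{thm:tests}}
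Let $A$ be the adjacency matrix. Suppose that the means of a statistic under the two hypotheses differ by $M$, and that its two variances add up to $V$. Then
\begin{equation}\label{eq:test}
\TV\ge1-\frac{4V}{M^2}\qquad\text{and}\qquad\TV\ge\frac{M^2}{2(M^2+V)}.
\end{equation}
The first bound is Chebyshev's inequality. The second is Cauchy--Schwarz, applied after centering the statistic under $H_0$.

Passing to subsequences, we may assume that each of $p$ and $\gamma$ either tends to $0$ or is bounded away from $0$. In this section constants may depend on the bounds assumed in each case.

\subsubsection*{Case 1: $\gamma\gtrsim1$ and $p\gtrsim1$.}
Here $a\gtrsim1$ and $t\lesssim1$. Let $W_0=W-\iota ax_dy_d$. Averaging over the sign of $x_dy_d$ gives
\[
\iota\,\EE[B\sgn(x_dy_d)]=\tfrac12\PP(|W_0-t|<a|x_dy_d|)\ge\tfrac12\PP(|W_0|\le2)\,\PP(a|x_dy_d|>t+2)\gtrsim1.
\]
So under $H_1$ the sum $\iota\sum_{i<j}\sgn(x_{id}x_{jd})(A_{ij}-p)$ has mean at least $cn^2$ and variance $O(n^3)$. It follows that
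\[
\max_{z\in\{\pm1\}^n}\Big|\sum_{i<j}z_iz_j(A_{ij}-p)\Big|\gtrsim n^2
\]
with probability $1-o(1)$. Under $H_0$ this maximum is $O(n^{3/2})$ with probability $1-o(1)$, by Hoeffding's inequality and a union bound. Thus $\TV\to1$.

\subsubsection*{Case 2: $\gamma\gtrsim1$ and $p\to0$.}
Let $m=\min(n,\lfloor1/p\rfloor)$, so that $mp\asymp1$. We count the isolated vertices of the subgraph induced on $\{1,\dots,m\}$. The function $f(u)=(1-u)^{m-1}$ is convex, and $f''\gtrsim p^{-2}$ on $[0,2p]$. By Lemma \ref{lem:degree},
\[
M=m\,\EE\big[f(D)-f(p)-f'(p)(D-p)\big]\gtrsim m\,\EE\min\{(D/p-1)^2,1\}\gtrsim m.
\]
Resampling one point changes the count by at most $1$ plus its old and new degrees. By the Efron--Stein inequality and Lemma \ref{lem:degree}, the variance under $H_1$ is $O(m(1+m^2\EE D^2))=o(m^2)$. Under $H_0$ it is $O(m)$. Again $\TV\to1$.

\subsubsection*{Case 3: $\gamma\to0$, $p\to0$ and $\theta_4\gtrsim1$.}
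Take disjoint sets $I,J,J'$ of $m=\lfloor n/3\rfloor$ vertices each, and count signed wedges:
\[
T=\sum_{i\in I}\ \sum_{j\in J}\ \sum_{j'\in J'}(A_{ij}-p)(A_{ij'}-p).
\]
Under $H_0$ the mean is $0$ and the variance is at most $m^3p^2$. Under $H_1$, Lemma \ref{lem:degree} gives $M=m^3\norm g_2^2\gtrsim m^3p^2\gamma$. Conditioning on the points in $I$,
\[
\EE T^2=\sum_{i,i'\in I}\EE\Big[\big(mB^{(2)}(x_i,x_{i'})+m(m-1)g(x_i)g(x_{i'})\big)^2\Big].
\]
We have $B^{(2)}(x,x)\le D(x)+p$. By Lemma \ref{lem:twopoint}, the terms with $i=i'$ contribute $O(m^3p^2+m^5p^4\gamma^2)$. The other terms contribute at most
\[
\big(m^2\norm{B^{(2)}}_2+M\big)^2\le\big(Cm^2p^2\sqrt\gamma+M\big)^2.
\]
Since $\theta_4\gtrsim1$, we have $m\sqrt\gamma\to\infty$. Therefore $V/M^2\lesssim\theta_4^{-2}+o(1)$.

\subsubsection*{Case 4: $\gamma\to0$, $\theta_3\gtrsim1$, and either $p\gtrsim1$ or $\theta_4\lesssim1$.}
In both situations $aL^3\to0$; in the second one this is because $a^4\le\norm\alpha_4^4\lesssim n^{-1/2}$. We count signed triangles:
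\[
T=\sum_{i<j<k}(A_{ij}-p)(A_{jk}-p)(A_{ik}-p).
\]
Under $H_0$ the mean is $0$ and the variance is at most $n^3p^3$. Under $H_1$, Lemma \ref{lem:triangle} gives $M^2\gtrsim n^3p^3\theta_3^2$. Sorting pairs of triangles by the number of common vertices,
\[
\Var\,T\lesssim n^3\,\EE\big[|B|\,|B|^{(2)}\big]+n^4\,\EE\big[|B|(B^{(2)})^2\big]+n^5\,\EE_x\Big[\big(\EE_yB(x,y)B^{(2)}(x,y)\big)^2\Big].
\]
By Cauchy--Schwarz, the last expectation is at most $\EE[(D(x)+p)|B|(B^{(2)})^2]$. Using $|B|\le K+p$, Lemma \ref{lem:twopoint} and \eqref{eq:holder}, we find that the three expectations are $O(p^3)$, $O(p^5L^2\gamma)$ and $O(p^6L^2\gamma)$. Since $np\gtrsim1$ and $\norm\alpha_4\le\norm\alpha_3$,
\[
\frac V{M^2}\lesssim\theta_3^{-2}+\frac{L}{n\norm\alpha_3^2}=\theta_3^{-2}+pL^2\theta_3^{-2/3}\lesssim\theta_3^{-2/3}.
\]

\medskip
These cases suffice. Cases 1 and 2 settle $\gamma\gtrsim1$, so let $\gamma\to0$. If $p\gtrsim1$, then $\theta\asymp\theta_3$ and Case 4 applies. Let $p\to0$. If $\theta\to\infty$, then along a subsequence either $\theta_4\to\infty$, or $\theta_4\lesssim1$ and $\theta_3\to\infty$. The first bound in \eqref{eq:test} then gives $\TV\to1$. If $\theta\gtrsim1$, then along a subsequence either $\theta_4\gtrsim1$, or $\theta_4\to0$ and $\theta_3\gtrsim1$. The second bound in \eqref{eq:test} then gives $\TV\gtrsim1$. \qed

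\section{Proof of the lower bound}
We treat the two models together, under the hypotheses of Theorem \ref{thm:signs}. In both of them
\begin{equation}\label{eq:small}
a^2\ell^3\to0 .
\end{equation}
Indeed, $a^4\lesssim n^{-1/2}$ in the Gaussian model, and $a^2=\theta_3^2/(npL)^3$ on the sphere. A quantity is called \emph{negligible} if it is $O(n^{-m})$ for every fixed $m$, uniformly in the index $k$ below.

For $0\le k\le d$ and independent uniform signs $\eps_l$, let
\[
S_k=\sum_{l\le k}\eps_l\alpha_lx_ly_l,\qquad w_k=\iota\sum_{l>k}\alpha_lx_ly_l,\qquad K_k(x,y)=\PP_\eps(w_k+S_k\ge t),
\]
and put $\sigma_k^2=\sum_{l\le k}\alpha_l^2$. Then $G(K_0)$ is the geometric graph and $G(K_d)=G^\pm$. The law of $y$ is invariant under sign changes, so $\EE_yK_d(x,y)=\EE_yK(x,y)$. The right side is $D(x)$ in the Gaussian model and $p$ on the sphere.

We first show that $K_d$ is almost constant. Let
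\[
\eta=L\big(\sqrt\ell\,\norm\alpha_4^2+\ell^2a^2\big)+n^{-5}.
\]
By \eqref{eq:small}, $\eta\to0$.

\begin{lemma}\label{lem:flat}
We have $t^2\lesssim L$, $\ \bP(t)\asymp p$, $\ \phi(t)\lesssim p\sqrt L$, and $\PP(|K_d-p|>C_1\eta p)\le n^{-10}$ for a constant $C_1$.
\end{lemma}
\begin{proof}
Let $b_l=\alpha_l|x_ly_l|$. Apply \eqref{eq:tail} with $j=2,3$ and $\lambda=11\ell$, and use \eqref{eq:small}. Outside an event of probability $n^{-10}$,
\[
\big|\norm b_2^2-1\big|\lesssim\frac\eta L,\qquad
\norm b_3^3\lesssim\norm\alpha_3^3+\sqrt\ell\,a\norm\alpha_4^2+\ell^3a^3\lesssim\frac{\eta}{L^{3/2}}.
\]
When these bounds hold, $K_d\le e^{-t^2/4}$ by Hoeffding's inequality. Hence $p=\EE K_d\le e^{-t^2/4}+n^{-10}$, and so $t^2\lesssim L$. Under the same bounds, \eqref{eq:cramer} and \eqref{eq:mills} now give
\[
K_d=\bP(t/\norm b_2)(1+O(\eta))=\bP(t)(1+O(\eta)).
\]
Taking expectations shows that $p=\bP(t)(1+O(\eta))$, and the lemma follows.
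\end{proof}

\subsection{Randomizing one sign}
For $k\ge1$ define
\[
\delta_k(x,y)=\EE_\eps\big[\eps_k\one\{w_k+S_k\ge t\}\big],\qquad\Lambda_k=\frac{\delta_k^2}{K_k(1-K_k)},
\]
with $0/0=0$. Fixing $\eps_k=\iota$ turns $K_k$ into $K_{k-1}$, so $K_{k-1}=K_k+\iota\delta_k$. Changing the sign of $x_k$ or of $y_k$ leaves $K_k$ unchanged and reverses the sign of $\delta_k$.

\begin{lemma}\label{lem:cycles}
$\displaystyle\Ent\big[G(K_{k-1})\,\|\,G(K_k)\big]\le\sum_{m=3}^n\frac{n^m}{2m}\tr\Lambda_k^m$.
\end{lemma}
\begin{proof}
Condition on the points up to the signs $z_i=\sgn(x_{ik})$, which remain independent and uniform. A pair $e=ij$ is an edge with probability $q_e$ in $G(K_k)$, and with probability $q_e+z_iz_j\delta_e$ in $G(K_{k-1})$. Here $q_e$ and $\delta_e$ are known, and $\Lambda_e:=\delta_e^2/(q_e(1-q_e))=\Lambda_k(x_i,x_j)$. Pairs with $q_e\in\{0,1\}$ have $\delta_e=0$ and may be ignored. The conditional likelihood ratio is
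\[
\EE_z\prod_{e=ij}\Big(1+z_iz_j\,\frac{\delta_e(A_e-q_e)}{q_e(1-q_e)}\Big).
\]
With an independent copy $z'$ of $z$, its second moment is
\[
1+\chi^2=\EE_{z,z'}\prod_{e=ij}\big(1+z_iz_i'z_jz_j'\Lambda_e\big)=\sum_{H}\ \prod_{e\in H}\Lambda_e,
\]
where $H$ runs over the edge sets in which every degree is even. Each such $H$ is an edge-disjoint union of cycles. Fixing one decomposition of each $H$, we get
\[
1+\chi^2\le\prod_{\text{cycles }\mathcal C}\Big(1+\prod_{e\in\mathcal C}\Lambda_e\Big).
\]
So the conditional relative entropy is at most $\sum_{\mathcal C}\prod_{e\in\mathcal C}\Lambda_e$. Average over the conditioning and use convexity. There are at most $n^m/(2m)$ cycles of length $m$.
\end{proof}

The next lemma bounds $\Lambda_k$ by an expression that is linear in the law of $S_k$, and can therefore be averaged over the points.

\begin{lemma}\label{lem:influence}
Let $S=\sum_{l\le k}b_l\eps_l$ and $\tau\in\RR$. Put $q=\PP(S\ge\tau)$, $\delta=\EE[\eps_k\one\{S\ge\tau\}]$ and $\Lambda=\delta^2/(q(1-q))$. Let $\cE=\{S\ge\tau\}$ if $\tau>0$, and $\cE=\{S<\tau\}$ if $\tau\le0$. Then $\Lambda\le2\PP(\cE)$. Moreover, if $\beta\ge|b_k|$ and $v^2=\sum_{l:|b_l|\le\beta}b_l^2>0$, then
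\[
\Lambda\le50\,\beta^2v^{-4}\,\EE[S^2\one_\cE].
\]
\end{lemma}
\begin{proof}
We may assume that all $b_l\ge0$. Since $S$ is symmetric and takes finitely many values, we may also assume that $\tau>0$. Then $q=\PP(\cE)\le\frac12$, so $\Lambda\le2\delta^2/q$. As $|\delta|\le q$, the first bound follows.

Let $I=[\tau,\tau+2\beta]$. Then
\[
\delta=\PP(\eps_k=1,\ \tau\le S<\tau+2b_k)\le\PP(S\in I).
\]
Let $f(u)=\min\{(u-\tau)_+,4\beta\}$. This function is non-decreasing, and $f(u+2b_l)-f(u)=2b_l$ when $u\in I$ and $b_l\le\beta$. Therefore
\begin{align*}
4\beta\,\EE[S\one_\cE]\ \ge\ \EE[Sf(S)]&=\sum_lb_l\,\EE\big[(f(S+2b_l)-f(S))\one\{\eps_l=-1\}\big]\\
&\ge\sum_{b_l\le\beta}b_l^2\,\EE\big[(1-\eps_l)\one\{S\in I\}\big].
\end{align*}
Each $\eps_l$ has non-negative correlation with every non-decreasing function of $S$. Hence $\EE[\eps_l\one\{S\in I\}]\le\EE[\eps_l\one_\cE]$, and the right side is non-negative. It follows that
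\[
\sum_{b_l\le\beta}b_l^2\,\EE[\eps_l\one\{S\in I\}]\le\beta\,\EE[S\one_\cE].
\]
Combining the last two displays gives $v^2\,\PP(S\in I)\le5\beta\,\EE[S\one_\cE]$. By Cauchy--Schwarz, $\delta^2\le25\beta^2v^{-4}q\,\EE[S^2\one_\cE]$.
\end{proof}

\subsection{The weight of a cycle}
\begin{lemma}\label{lem:trace}
Suppose that $\sigma_k\ge n^{-3}$, and let $\mu_k=pL\alpha_k^2/\sigma_k$. Then $\tr\Lambda_k^m\le(C\mu_k)^m$ for all $m\ge3$.
\end{lemma}
\begin{proof}
We drop the index $k$ from $\Lambda,\mu,\sigma,S,w$. Let $N=\sigma^2/\alpha_k^2\ge1$. Then $\mu=pL\sigma/N$, and so $1/N\lesssim n^4\mu$. We will find functions $\psi,\cR\ge0$ such that
\begin{equation}\label{eq:goal}
\Lambda^{(2)}(x,x')\lesssim\mu^2\psi(x)\psi(x')+\cR(x,x'),\qquad\norm\psi_2\lesssim1,\qquad N^2\norm\cR_2\text{ is negligible}.
\end{equation}

\subsubsection*{Step 1: A pointwise bound.}
Apply Lemma \ref{lem:influence} with $b_l=\alpha_lx_ly_l$, $\tau=t-w$ and $\beta=\alpha_k\max(1,|x_ky_k|)$. Since $\alpha$ is non-decreasing,
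\[
v^2\ge v_0^2:=\sum_{l\le k}\alpha_l^2x_l^2y_l^2\,\one\{|x_ly_l|\le1\}.
\]
For Gaussian points, $\EE v_0^2=2c_1\sigma^2$ with an absolute constant $c_1>0$. Let $Z=\one\{v_0^2<c_1\sigma^2\}$. As $\sum_{l\le k}\alpha_l^4\le\sigma^4/N$, Hoeffding's inequality gives $\EE Z\lesssim e^{-cN}$. The two bounds of Lemma \ref{lem:influence} yield
\begin{equation}\label{eq:pointwise}
\Lambda\lesssim\EE_\eps[Y\one_\cE],\qquad Y:=\frac{\beta^2S^2}{\sigma^4}+Z .
\end{equation}
For each fixed $r$, the Khintchine and Minkowski inequalities give $\norm S_r\lesssim\sigma$. Hence $\norm Y_r\lesssim1/N$, with constants depending on $r$. In particular, $\norm\Lambda_2\lesssim1/N$.

Below, primed quantities are formed from $x'$, the same point $y$, and independent signs $\eps'$. Thus $\Lambda^{(2)}\lesssim\EE_{y,\eps,\eps'}[YY'\one_\cE\one_{\cE'}]$. By H\"older's inequality, the contribution of any event of negligible probability may be put into $\cR$.

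Call a $2\times2$ covariance matrix \emph{good} if it is within $1/(4L)$ of the identity in operator norm. The corresponding Gaussian density satisfies
\begin{equation}\label{eq:good}
f(z)\lesssim e^{-\lambda|z|^2/2},\qquad\lambda=\Big(1+\frac1{4L}\Big)^{-1},
\end{equation}
and $e^{-\lambda t^2/2}\lesssim\phi(t)$ because $t^2\lesssim L$. The matrices considered below have entries of the form $\sum\alpha_l^2x_l^2$ or $\sum\pm\alpha_l^2x_lx_l'$. By \eqref{eq:tail}, such an entry deviates by $c/L$ from its Gaussian mean with probability $O(\exp(-c'/(L^2a^2)))$. By \eqref{eq:small}, this is negligible.

We may compute the expectations over $y$ in Steps 2 and 3 as if $y$ were Gaussian. On the sphere this is justified by domination. For fixed $x,x',\eps,\eps'$, the non-negative integrand depends on $k+2\le d/2$ linear forms in $y$ in Step 2, and on five linear forms in Step 3.

\subsubsection*{Step 2: The case $\sigma^2L\le c_2$, where $c_2$ is a small constant.}
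Given $x,x'$, the pair $(w,w')$ is Gaussian and independent of $y_1,\dots,y_k$. Its covariance matrix has Gaussian mean $(1-\sigma^2)\mathrm I_2$, so it is good outside a negligible event. On $\cE$ we have $|w-t|\le|S|$, and hence $w^2\ge t^2-2t|S|$. For a good covariance, \eqref{eq:good} gives
\[
\PP(\cE\cap\cE'\mid x,x',\eps,\eps',y_1,\dots,y_k)\lesssim\phi(t)^2\,|S|e^{t|S|}\,|S'|e^{t|S'|}.
\]
The variables $Y,Y'$ are determined by this conditioning. By Cauchy--Schwarz, the contribution to $\Lambda^{(2)}$ is at most $C\phi(t)^2\psi_0(x)\psi_0(x')$, where
\[
\psi_0(x)^2=\EE_{y,\eps}\big[Y^2S^2e^{2t|S|}\big].
\]
To bound $\norm{\psi_0}_2$ we may take $x$ Gaussian as well, since $\psi_0$ depends only on $x_1,\dots,x_k$. Then $\EE e^{uS}=\prod_{l\le k}(1-u^2\alpha_l^2)^{-1/2}\lesssim1$ for $|u|\sigma\le\frac12$. If $c_2$ is small enough, this applies to $u=\pm6t$. H\"older's inequality gives $\norm{\psi_0}_2\lesssim\sigma/N$. Since $\phi(t)\sigma/N\lesssim\mu$, we obtain \eqref{eq:goal} with $\psi=N\psi_0/\sigma$.

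\subsubsection*{Step 3: The case $\sigma^2L>c_2$.}
Now $N\ge c_2/(La^2)\gg\ell$, so the event that $Z=1$ or $Z'=1$ is negligible. Put $U=w+S$. We claim that
\[
\EE_\eps[S^2\one_\cE]\le\EE_\eps[S^2\one\{U\ge t\}].
\]
If $w<t$, the two events coincide. If $w\ge t$, then $\cE\subset\{S<0\}$ and $\{S>0\}\subset\{U\ge t\}$, and the claim follows from the symmetry of $S$. It is therefore enough to bound
\begin{equation}\label{eq:step3}
\sigma^{-8}\,\EE_y\big[\beta^2\beta'^2S^2S'^2\,\one\{U\ge t,\ U'\ge t\}\big].
\end{equation}
Outside a negligible set of $(x,x',\eps,\eps')$, the covariance matrix of $(U,U')$ is good, and
\[
\sum_{l\le k}\alpha_l^2x_l^2\le2\sigma^2,\qquad\sum_{l\le k}\alpha_l^2x_l'^2\le2\sigma^2,\qquad\alpha_k(|x_k|+|x_k'|)\le L^{-1/2}.
\]
Indeed, these three conditions fail with probability $O(e^{-cN}+e^{-c/(La^2)})$. The integrand in \eqref{eq:step3}, including the factor $\sigma^{-8}$, is at most $YY'$, so the exceptional set goes into $\cR$.

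Outside that set, condition on $(U,U')$ and let $R^2=U^2+U'^2$. Before conditioning, the covariances of $S,S'$ with $U,U'$ are at most $2\sigma^2$ in absolute value, and those of $y_k$ are at most $L^{-1/2}$. Thus $S$ and $S'$ are conditionally Gaussian, with variance at most $2\sigma^2$ and mean $O(\sigma^2R)$. Likewise $y_k$ has conditional variance at most $1$ and mean $O(R/\sqrt L)$. Since $\sigma\lesssim\sigma^2\sqrt L$,
\[
\EE\big[\beta^2\beta'^2S^2S'^2\mid U,U'\big]\lesssim\alpha_k^4(1+x_k^2)(1+x_k'^2)\,\sigma^8L^2\,(1+R^2/L)^4 .
\]
By \eqref{eq:good} and Lemma \ref{lem:flat},
\[
\EE\big[(1+R^2/L)^4\,\one\{U\ge t,\ U'\ge t\}\big]\lesssim\Big(\int_t^\infty(1+z^2/L)^4e^{-\lambda z^2/2}\,dz\Big)^2\lesssim\bP(t)^2\lesssim p^2 .
\]
So \eqref{eq:step3} is at most $C(pL\alpha_k^2)^2(1+x_k^2)(1+x_k'^2)$. As $\sigma\le1$, this gives \eqref{eq:goal} with $\psi(x)=1+x_k^2$.

\subsubsection*{Final step.}
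By \eqref{eq:goal}, $\tr\Lambda^4=\norm{\Lambda^{(2)}}_2^2\lesssim\mu^4$. Hence the eigenvalues of $\Lambda$ have $4$-norm at most $C\mu$. This proves the lemma for $m\ge4$, and shows that the operator norm of $\Lambda$ is at most $C\mu$. Finally, since $\Lambda\ge0$ pointwise,
\[
\tr\Lambda^3=\EE[\Lambda\Lambda^{(2)}]\lesssim\mu^2\langle\psi,\Lambda\psi\rangle+\norm\Lambda_2\norm\cR_2\lesssim\mu^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
The weights $\alpha_k^2$ add up to $1$. The sequence $\alpha_k$ is non-decreasing and $\sigma_k^{-3/2}$ is decreasing, so Chebyshev's sum inequality gives
\[
\sum_k\alpha_k^3\sigma_k^{-3/2}\le\norm\alpha_3^3\sum_k\frac{\sigma_k^2-\sigma_{k-1}^2}{\sigma_k^{3/2}}\le\norm\alpha_3^3\int_0^1u^{-3/4}\,du=4\norm\alpha_3^3 .
\]
In other words, $\sum_k(n\mu_k)^{3/2}\le4\theta_3$. In particular, every $n\mu_k$ is small.

Let $k_0\ge0$ be the last index with $\sigma_{k_0}<n^{-3}$. For $k>k_0$, Lemmas \ref{lem:cycles} and \ref{lem:trace} bound the relative entropy of the $k$th step by $C(n\mu_k)^3$. By Pinsker's inequality,
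\[
\TV(G(K_{k_0}),G(K_d))\lesssim\sum_{k>k_0}(n\mu_k)^{3/2}\lesssim\theta_3 .
\]

The first $k_0$ coordinates are handled at once. Comparing both kernels with $\one\{w_{k_0}\ge t\}$ gives
\[
\EE|K_0-K_{k_0}|\le2\,\PP(|w_{k_0}-t|\le|S_{k_0}|).
\]
Outside a negligible set of $x$ we have $\sum_{l>k_0}\alpha_l^2x_l^2\ge\frac12$. For such $x$ and Gaussian $y$, the variable $w_{k_0}$ has a bounded density and is independent of $S_{k_0}$. So the probability above is $O(\sigma_{k_0}+n^{-3})=O(n^{-3})$. By domination, the same holds on the sphere. Now \eqref{eq:couple} gives $\TV(G(K_0),G(K_{k_0}))\lesssim1/n$.
\end{proof}

\subsection{Comparison with the Erd\H os--R\'enyi graph}
Let $\tilde K=K_d$ where $|K_d-p|\le C_1\eta p$, and let $\tilde K=p$ elsewhere. By Lemma \ref{lem:flat}, $\EE|\tilde K-K_d|\le n^{-10}$. By \eqref{eq:couple}, we may replace $G^\pm$ with $G(\tilde K)$.

\begin{lemma}\label{lem:gauss}
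In the Gaussian model, $\TV(G(\tilde K),G(n,p))\le C\theta_4+o(1)$.
\end{lemma}
\begin{proof}
Let $\kappa=(\tilde K-p)/\sqrt{p(1-p)}$ and $h(x)=\EE_y\kappa(x,y)$. Recall that $\EE_yK_d=D$, and that $\gamma\to0$ by \eqref{eq:small}. By Lemma \ref{lem:twopoint} and the definition of $\eta$,
\[
|\EE\kappa|\lesssim n^{-9},\qquad\norm h_2^2\lesssim p\gamma+n^{-9},\qquad\norm\kappa_\infty^2\lesssim p\eta^2\lesssim p\gamma\ell^4+n^{-10}=o(1/n).
\]
Let $\xi_i=(x_i,x_i')$ consist of two independent points, and put $H(\xi_i,\xi_j)=\kappa(x_i,x_j)\kappa(x_i',x_j')$. As in Lemma \ref{lem:cycles},
\[
1+\chi^2=\EE\prod_{i<j}\big(1+H(\xi_i,\xi_j)\big)\le\EE\exp\Big(\sum_{i<j}H(\xi_i,\xi_j)\Big).
\]
Consider the Hoeffding decomposition
\[
H(\xi_i,\xi_j)=H_0+H_1(\xi_i)+H_1(\xi_j)+H_2(\xi_i,\xi_j).
\]
Here $H_0=(\EE\kappa)^2$, $\ H_1(\xi)=h(x)h(x')-H_0$, and $H_2$ has mean zero in each variable. The sum in the exponent equals $o(1)+T_1+T_2$, where $T_1=(n-1)\sum_iH_1(\xi_i)$ and $T_2=\sum_{i<j}H_2(\xi_i,\xi_j)$.

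The terms of $T_1$ are independent, centered and uniformly $o(1)$. Hence
\[
\EE e^{2T_1}\le\exp(Cn^3\norm h_2^4)\le\exp(C\theta_4^2+o(1)).
\]
Applying \eqref{eq:rio} first to the sum over $j$ and then to the sum over $i<j$ gives $\norm{T_2}_r\le rn\norm{H_2}_\infty$ for $r\ge2$. Since $\EE T_2=0$ and $n\norm{H_2}_\infty\to0$, expanding the exponential yields $\EE e^{2T_2}=1+o(1)$. By Cauchy--Schwarz, $\log(1+\chi^2)\le C\theta_4^2+o(1)$.
\end{proof}

\begin{lemma}\label{lem:sphere}
In the spherical model, $\TV(G(\tilde K),G(n,p))\to0$.
\end{lemma}
\begin{proof}
Let $q=2C_1\eta p$. We have $\norm\alpha_4^2=a=d^{-1/2}=\theta_3(npL)^{-3/2}$ and $npL\gtrsim\ell$. Therefore
\[
nq\lesssim\theta_3\Big(\frac{\ell}{npL}\Big)^{1/2}+\theta_3^2\Big(\frac{\ell}{npL}\Big)^2+n^{-4}\to0 .
\]
Write $\tilde K=(p-q/2)+qJ$, where $J=\frac12+(\tilde K-p)/q$ takes values in $[0,1]$. Then $G(\tilde K)$ can be sampled as follows. Mark each pair independently with probability $q$. A marked pair $ij$ is an edge with probability $J(x_i,x_j)$, and an unmarked pair is an edge with probability $(p-q/2)/(1-q)$. If $J$ is replaced by $\frac12$, the same procedure produces $G(n,p)$.

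The marks are independent of the points. Since $nq\to0$, the marked pairs form a forest with probability $1-o(1)$. Fix such a forest, and let $j$ be a leaf attached to $i$. The point $x_j$ affects only the pair $ij$, so after integrating it out, that pair is an edge with probability $\EE_yJ(x_i,y)$. Because $\EE_yK_d=p$, replacing this probability by $\frac12$ costs at most
\[
\EE_x\big|\EE_yJ(x,y)-\tfrac12\big|\le n^{-10}/q
\]
in total variation. Delete the leaf and repeat. The expected number of marked pairs is at most $n^2q$, so the total cost is at most $n^{-8}$.
\end{proof}

Theorem \ref{thm:signs} and Lemma \ref{lem:sphere} prove Theorem \ref{thm:sphere}. Theorem \ref{thm:signs} and Lemma \ref{lem:gauss} give $\TV(G(n,p),G(n,p,\alpha))\le C\theta+o(1)$ when $\theta$ is below a small constant, and for larger $\theta$ this bound is trivial. Together with Theorem \ref{thm:tests}, this proves Theorem \ref{thm:main}. \qed

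\end{document}
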